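\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,booktabs,algorithm,algpseudocode}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\Exp}{\operatorname{Exp}}
\newcommand{\Log}{\operatorname{Log}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\grad}{\operatorname{grad}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\br}{\mathbb{R}}
\newcommand{\HC}{\mathcal{H}}
\newcommand{\xs}{x^\star}

\title{An Exponential Gap between Riemannian and Euclidean\\ Cutting-Plane Methods}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
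The ellipsoid method finds a point of a convex body from a separation oracle in time $\poly(d,\log(1/\epsilon))$. It is the classical route to polynomial-time convex and convex-concave optimization. A Riemannian counterpart has been sought since 2018, and one is known for constant curvature. We prove that none exists for general Hadamard manifolds. Even if the curvature is $-1+O(1/d)$, the body is a geodesic ball, and exact exponential maps, logarithms and parallel transports have unit cost, every randomized algorithm needs $\epsilon^{-\Omega(1)}$ operations in dimension $d=\log^3(1/\epsilon)$, and $2^{\Omega(d)}$ operations when $\epsilon=2^{-3d^2}$. If the derivative of the curvature is also bounded, the complexity at $\epsilon=2^{-d}$ is $d^{\Theta(\log d)}$. Finally, when the manifold is given through its metric tensor, deterministic minimization of Lipschitz geodesically convex functions needs superpolynomially many operations. In that model, this answers an open question of Criscitiello, Mart\'inez-Rubio and Boumal in the negative.
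\end{abstract}

\section{Introduction}
Much of the theory of Riemannian optimization asks which Euclidean guarantees survive curvature. For geodesically convex-concave min-max problems, Jordan, Lin and Vlatakis-Gkaragkounis~\cite{JLV} asked whether Riemannian algorithms must lose anything in their dependence on the accuracy and the condition number. Building on Zhang, Zhang and Sra~\cite{ZZS}, they showed that extragradient and gradient descent ascent keep their Euclidean rates, up to factors that tend to one as the manifold flattens.

Those rates are dimension-free, and they are polynomial in either the condition number or $1/\epsilon$. Euclidean optimization has a second regime, in which one pays polynomially for the dimension $d$ and only logarithmically for everything else. Its basic tool is the ellipsoid method~\cite{GLS,NY}. The method needs only a halfspace, at each query point, that contains the solutions. For this reason it applies alike to feasibility, minimization and saddle-point problems~\cite{NOR}.

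A Riemannian version was asked for by Allen-Zhu et al.~\cite{AGLOW} and Rusciano~\cite{Rus}, and was the subject of a COLT open problem by Criscitiello, Mart\'inez-Rubio and Boumal~\cite{CMB}. Two facts have made a positive answer plausible. In a unit ball of a Hadamard manifold of bounded curvature, $O(d^2\log(1/\epsilon))$ well-placed cuts suffice~\cite{Rus}, although no efficient way of placing them is known. In constant curvature, the Euclidean ellipsoid method can be run in a chart where geodesics are straight~\cite{CMB}. This leaves the following question:
\begin{center}
\emph{Does bounded curvature suffice for a polynomial-time cutting-plane method?}
\end{center}

\subsection{Our Contributions}
We show that it does not. An algorithm for a class of manifolds must access the geometry in some way, and we consider two models. In the \emph{geodesic model} it obtains exact geodesics at unit cost. In the \emph{metric model} it evaluates the metric tensor and its derivatives. The table counts all oracle calls, including calls to the geometry.

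\begin{center}\small
\begin{tabular}{lllll}
\toprule
\textbf{Problem} & \textbf{Geometry} & \textbf{Regime} & \textbf{Complexity} & \textbf{Result}\\
\midrule
\multicolumn{5}{c}{\emph{Geodesic model, randomized algorithms}}\\
Convex feasibility & constant curvature & any & $O(d^2\log(1/\epsilon))$ & method of \cite{CMB}\\
Convex feasibility & curvature $-1+o(1)$ & $d=\log^3(1/\epsilon)$ & $\epsilon^{-\Omega(1)}$ & Thm.~\ref{thm:main}\\
Convex feasibility & curvature $-1+o(1)$ & $\epsilon=2^{-3d^2}$ & $2^{\Omega(d)}$ & Thm.~\ref{thm:main}\\
Convex feasibility & $R$, $\nabla R$ bounded & $\epsilon=2^{-d}$ & $d^{\Theta(\log d)}$ & Thms.~\ref{thm:smooth}, \ref{thm:upper}\\
\midrule
\multicolumn{5}{c}{\emph{Metric model, deterministic algorithms}}\\
Convex minimization & flat & $\epsilon=e^{-d^3}$ & $d^{\Omega(\log d)}$ & Thm.~\ref{thm:metric}\\
\bottomrule
\end{tabular}
\end{center}

Our main contribution is Theorem~\ref{thm:main}. We place a weak lens around a hidden target in hyperbolic space. In high dimension, the geodesics requested by the algorithm miss the lens, so the geometry it sees is exactly hyperbolic. Every geodesic \emph{to the target} crosses the lens, however, so the target appears slightly displaced, by an amount that depends on the observer. We design these displacements so that correcting one coordinate changes the apparent target in all finer coordinates. The separation oracle then makes the algorithm step through all the values of a counter.

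Secondly, we determine how much smoothness helps. Bounding one derivative of the curvature lowers the complexity to quasi-polynomial, and bounding any fixed number of further derivatives does not make it polynomial. Thirdly, we prove a quasi-polynomial lower bound in the metric model when the cuts are subgradients of one Lipschitz geodesically convex function. We do not settle the case of such subgradients combined with unit-cost geodesics.

\section{Preliminaries and Technical Background}
\paragraph{Riemannian geometry.} A Hadamard manifold is complete and simply connected, with nonpositive sectional curvature. On such a manifold, geodesics between two points are unique and $\Log_x=\Exp_x^{-1}$ is $1$-Lipschitz. We write $B(x,r)$ for a closed geodesic ball, $R$ for the curvature tensor and $\Gamma$ for parallel transport. In coordinates, $|\cdot|$ is the Euclidean norm. Tensors and derivatives are measured in operator norm, and $\|\phi\|_{C^p}=\max_{q\le p}\sup\|D^q\phi\|$.

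The Klein model of hyperbolic space is the open unit ball of $\br^d$ with the metric
\begin{equation}\label{eq:klein}
G_0(x)[v,v]=\frac{|v|^2}{1-|x|^2}+\frac{(x\cdot v)^2}{(1-|x|^2)^2}.
\end{equation}
Its geodesics are chords, and its distance satisfies $\dist_0(x,y)\ge|x-y|$. For a unit vector $\xi$, the Busemann function
\[
\beta(x,\xi)=\log(1-x\cdot\xi)-\tfrac12\log(1-|x|^2)
\]
has a unit $G_0$-gradient in $x$, which points directly away from $\xi$. Let $\Xi(x,y)$ be the point at which the ray from $x$ through $y$ meets the unit sphere. Then
\begin{equation}\label{eq:busemann}
\dist_0(x,y)=\max_{|\xi|=1}\ \big(\beta(x,\xi)-\beta(y,\xi)\big),\qquad\text{attained at }\xi=\Xi(x,y).
\end{equation}

\begin{definition}
For $p\ge2$, the class $\HC_d^p$ consists of the metrics $e^{2\phi}G_0$ with $\phi$ smooth, supported in $\{|x|\le0.6\}$, and $\|\phi\|_{C^p}\le1/d$. The base point is $o=0$.
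\end{definition}
The curvature of such a metric on a $G_0$-orthonormal pair $e_1,e_2$ is
\[
e^{-2\phi}\Big(-1-\|d\phi\|^2+\sum_{i=1,2}\big(d\phi(e_i)^2-\nabla^2\phi(e_i,e_i)\big)\Big)=-1+O(1/d).
\]
For large $d$ these are therefore Hadamard manifolds. If $p\ge3$, they also satisfy $\|\nabla R\|=O(1/d)$.

\paragraph{Cuts and convex feasibility.} We study the problem that the ellipsoid method solves in $\br^d$.
\begin{definition}
In the \emph{$\epsilon$-feasibility problem}, an unknown closed geodesically convex set $S\subseteq B(o,1)$ contains a ball $B(\xs,\epsilon)$. At a query $x$, the \emph{separation oracle} either reports $x\in S$ or returns a unit tangent vector $g$ with $\langle g,\Log_xz\rangle<0$ for all $z\in S$. The task is to output a point of $S$.
\end{definition}
A unit vector $g$ at $x$ is a \emph{cut of depth $r$} if $\langle g,\Log_x\xs\rangle\le-r$. Since $\Log_x$ is $1$-Lipschitz, a cut of depth greater than $\epsilon$ separates $x$ from $B(\xs,\epsilon)$.

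Min-max problems produce cuts in the same way. Let $f$ be geodesically strongly-convex-strongly-concave with modulus $\mu$ on a product manifold, with saddle point $\xs$. Let $F$ consist of a subgradient in the minimizing variable and a negated supergradient in the maximizing variable. Then
\begin{equation}\label{eq:minty}
\langle F(x),\Log_x\xs\rangle\le-\mu\dist(x,\xs)^2 .
\end{equation}
This is the strong Minty condition. Together with a bound on $\|F\|$, it is enough for the last-iterate analysis of Riemannian gradient descent ascent (RGDA) in~\cite{JLV}.

\paragraph{Access to the geometry.} Points and vectors are written in fixed coordinates. Our lower bounds allow unlimited computation between oracle calls.
\begin{definition}
In the \emph{geodesic model}, a call specifies a geodesic segment, either by its endpoints or by its initial point and velocity. The answer is the whole segment, together with all derivatives of the metric along it.
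\end{definition}
One call thus gives $\Exp$, $\Log$, the distance, parallel transport, and their derivatives, all exactly.
\begin{definition}
In the \emph{metric model}, the manifold is $\br^d$ with a metric $G$, and $f$ is to be minimized over $\{|x|\le1\}$. A call at $x$ returns all derivatives of $G$ at $x$. If $|x|\le1$, it also returns $f(x)$ and the subdifferential of $f$ at $x$.
\end{definition}

\section{The Complexity of Riemannian Cutting-Plane Methods}
We first describe the random instance behind the main theorem, and then state the results. The proofs are in Appendices~\ref{app:lower}--\ref{app:metric}.

\subsection{The hard instance}\label{sec:instance}
Fix integers $p\ge2$ and $n,m,k\ge1$ with $nmk\le d/2$, and a small $\ell>0$. Split $x\in\br^d$ into blocks $x_{j,s}\in\br^k$, for \emph{levels} $1\le j\le n$ and $1\le s\le m$, and a remainder $x_0\in\br^{d_0}$ with $d_0\ge d/2$. The scales are
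\begin{equation}\label{eq:scales}
h_0=\ell,\qquad w_j=\ell\,h_{j-1}^{\,p-1},\qquad h_j=\ell\,w_j .
\end{equation}
The target $\xs$ is uniform on the sphere of radius $1/2$ in the $x_0$-coordinates, and $S=B(\xs,\epsilon)$. The \emph{lens} is $U=\{x:|x-\xs|\le1/10\}$. The metric, built in Lemma~\ref{lem:lens}, equals $G_0$ outside $U$.

A \emph{node} of level $j$ is a word $v\in\{1,\dots,m+1\}^{j-1}$, and a \emph{leaf} is a word of length $n$. Each node of level $j\le n$ has $m$ \emph{keys} $c_{v,1},\dots,c_{v,m}$, drawn uniformly from the ball of radius $w_j$ in $\br^k$. All random choices are independent. We say that
\[
x\ \ \begin{cases}
\text{\emph{matches} } c_{v,s}&\text{if } |x_{j,s}-c_{v,s}|\le h_j,\\
\text{is \emph{near} } c_{v,s}&\text{if } h_j<|x_{j,s}-c_{v,s}|\le200h_j,\\
\text{is \emph{far} from } c_{v,s}&\text{otherwise.}
\end{cases}
\]
Order the leaves lexicographically. Every leaf except the last has the form $v\,s\,(m+1)\cdots(m+1)$ for unique $v$ and $s\le m$, and we call $c_{v,s}$ its key. This numbers the keys from $1$ to
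\[
N=(m+1)^n-1 .
\]

\begin{algorithm}[ht]
\caption{Key selection at a query $x$}\label{alg:scan}
\begin{algorithmic}
\State $v\gets$ the empty word.
\For{$j=1,\dots,n$}
\State $s\gets$ the least index such that $x$ does not match $c_{v,s}$, or $m+1$ if there is none.
\State \textbf{if} $s\le m$ and $x$ is near $c_{v,s}$ \textbf{then return} $c_{v,s}$.
\State $v\gets vs$.
\EndFor
\State \textbf{return} the key of the leaf $v$, or no key if $v$ is the last leaf.
\end{algorithmic}
\end{algorithm}

At $x\notin U$, the separation oracle returns the unit tangent vector dual to the following covector $e$.
\begin{itemize}
\item If $|x|>3/4$, then $e=x/|x|$.
\item If $|x|\le3/4$ and Algorithm~\ref{alg:scan} selects a key $c_{v,s}$ of level $j$, then $e$ equals $(x_{j,s}-c_{v,s})/|x_{j,s}-c_{v,s}|$ in block $(j,s)$ and zero elsewhere.
\end{itemize}
If $x\in U$ or no key is selected, the oracle reports $x\in S$ when this is true. Otherwise it returns the gradient of $\dist(\cdot,\xs)$.

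\subsection{Main results}
\begin{theorem}\label{thm:main}
There are absolute constants $c,C>0$ such that the following holds for all large $d$. Suppose that a randomized algorithm in the geodesic model solves $\epsilon$-feasibility with probability at least $1/2$ whenever the metric is in $\HC_d^2$ and $S$ is a geodesic ball. Then its worst-case number of oracle calls is at least
\[
\textnormal{(a)}\ \ \epsilon^{-c}\quad\text{if }\ 2^{-d^{1/3}}\le\epsilon\le d^{-C},
\qquad\qquad
\textnormal{(b)}\ \ 2^{d/3}\quad\text{if }\ \epsilon\le2^{-3d^2}.
\]
\end{theorem}

\begin{remark}
Subgradient steps solve this problem with $O(\epsilon^{-2})$ calls in every dimension. By part (a), their rate can be improved only polynomially, even when the dimension is polylogarithmic. In particular, the centerpoint method of~\cite{Rus} cannot be implemented with polynomially many calls to the geometry. The theorem also excludes any general scheme that maintains ellipsoids in tangent spaces, as contemplated in~\cite[Section~3]{CMB}, if its guarantee relies only on the validity of the cuts.
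\end{remark}

The same instances give a gap in the dependence on the condition number.

\begin{corollary}\label{cor:minty}
There are absolute constants $c,C>0$ such that the following holds for large $d$ and $2^{-d^{1/3}}\le\mu\le d^{-C}$. Let the metric be in $\HC_d^2$, let $\xs\in B(o,1)$, and let $F$ be a vector field with $\|F\|\le1$ that satisfies~\eqref{eq:minty} on $B(o,2)$. Finding a point within distance $1/20$ of $\xs$ with probability $1/2$ requires, in the worst case, $\mu^{-c}$ calls to $F$ and to the geodesic oracle.
\end{corollary}

\begin{remark}
RGDA solves this problem in $O(\mu^{-2})$ steps. In Euclidean space, the ellipsoid method with accuracy certificates~\cite{NOR} needs only $\poly(d,\log(1/\mu))$ operations. Our hard fields satisfy~\eqref{eq:minty}, but they are not monotone.
\end{remark}

Theorem~\ref{thm:main} bounds the curvature and not its derivatives, which is the standard assumption in~\cite{CMB,JLV,ZZS}. The next two theorems show what changes with more regularity.

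\begin{theorem}\label{thm:smooth}
For every $p\ge3$ there is $c>0$ such that, for large $d$ and $\epsilon\le2^{-d}$, every randomized algorithm that solves $\epsilon$-feasibility on $\HC_d^p$ with probability $1/2$ needs $d^{c\log d}$ calls in the geodesic model.
\end{theorem}

\begin{theorem}\label{thm:upper}
On Hadamard manifolds with $\|R\|,\|\nabla R\|=O(1)$, a deterministic algorithm in the geodesic model solves $\epsilon$-feasibility, for $\epsilon\le1/16$, with
\[
\big(d\log(1/\epsilon)\big)^{O(\log\log(1/\epsilon))}
\]
oracle calls and arithmetic operations. At $\epsilon=2^{-d}$ this is $d^{O(\log d)}$.
\end{theorem}

Our last result concerns subgradients of a single function.

\begin{theorem}\label{thm:metric}
For every $p\ge2$ there is $c>0$ such that the following holds for all large $d$. For every deterministic algorithm that makes at most $d^{c\log d}$ calls in the metric model, there exist
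\begin{itemize}
\item a smooth, complete, flat metric $G$ on $\br^d$ with $\|G-I\|_{C^p}\le1/d$, and
\item a $1$-Lipschitz geodesically convex function $f$ with a minimizer in $B(0,1/d)$,
\end{itemize}
for which the output $\hat x$ satisfies $f(\hat x)-\min f>e^{-d^3}$.
\end{theorem}

\begin{remark}
The open question of~\cite{CMB} asks for a deterministic method with $\poly(d)\log(1/\epsilon)$ subgradient queries and $\poly(d)$ operations per query, when radius and curvature are bounded. Theorem~\ref{thm:metric} rules this out in the metric model. That model covers all retractions and vector transports computed from derivatives of the metric. Since minimization is a special case of min-max optimization, the bound also holds for nonsmooth geodesically convex-concave problems.
\end{remark}

\paragraph{Discussions:} The lower bounds concern algorithms for a class of manifolds. They do not apply to a particular manifold known in closed form, such as the positive definite matrices. The two kinds of lower bound are also incomparable. Theorem~\ref{thm:main} grants exact geodesics, but uses the freedom of a separation oracle to return any valid cut. Theorem~\ref{thm:metric} grants true subgradients, but its flat instances would be easy with an exact exponential map.

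\section{Conclusions}
Curvature bounds are enough to carry dimension-free first-order rates over to manifolds. We have shown that they are not enough to carry over the ellipsoid method, even for metrics arbitrarily $C^2$-close to the hyperbolic one. It remains open whether a Lipschitz geodesically convex function can be minimized in polynomial time on every manifold of bounded curvature when subgradients and exact geodesics both have unit cost. By our results, such an algorithm must use more about a subgradient than the fact that its halfspace contains the near-optimal points. If it is deterministic, it must also make essential use of the geodesic oracle.

\appendix
\section{Related Work}
\paragraph{Min-max optimization on Riemannian manifolds.} The guarantees of~\cite{JLV,ZZS} were strengthened in~\cite{MRCP,RMP}, which enforce constraints and reduce the dependence on curvature. These bounds are polynomial in the condition number or in $1/\epsilon$.

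\paragraph{Lower bounds on Riemannian manifolds.} Let $\zeta\asymp1+r\sqrt{|\kappa|}$ for a ball of radius $r$ and curvature $\kappa<0$. Hamilton and Moitra~\cite{HM} and Criscitiello and Boumal~\cite{CB22} showed that the query complexity grows with $\zeta$. Wu et al.~\cite{Wu} and Criscitiello~\cite{Cri} proved the tight dimension-free bound $\Omega(\zeta/\epsilon^2)$. The closest earlier result is the $\widetilde\Omega(\zeta d)$ bound of~\cite{CB23} for the cutting-planes game, which is essentially our feasibility problem. All of these count queries on a known manifold, so by~\cite{Rus} they cannot be superpolynomial in $d$, $\zeta$ and $\log(1/\epsilon)$. Interior-point methods reach high accuracy for structured objectives~\cite{HNW}, and their barrier parameters must grow with the radius~\cite{CNW}. In all our results $\zeta=O(1)$.

\paragraph{Sources of the techniques.} Forcing an algorithm through a counter goes back to Klee and Minty~\cite{KM}. Lemma~\ref{lem:hard} follows the pattern of random zero-chain arguments~\cite{CDHS}. The lens uses envelopes of horospheres, as in Epstein~\cite{Eps}, and the eikonal equation of geometrical optics. Appendix~\ref{app:upper} uses a query rule reminiscent of the ``ellipsoid against hope''~\cite{PR}. Appendix~\ref{app:metric} is a resisting oracle~\cite{NY} built from cutoff functions, in the spirit of~\cite{CB22}.

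\section{Missing Proofs for the Lower Bounds in the Geodesic Model}\label{app:lower}
We use the notation of Section~\ref{sec:instance}. We write $a\lesssim b$ if $a\le d^{C}b$ for a constant $C$ that depends only on $p$. Throughout, $d$ is large and $\ell\le d^{-C_0}$, where $C_0=C_0(p)\ge2$ is large compared with all these constants.

\subsection{Technical lemmas}
Fix a smooth radial function $\chi:\br^k\to[0,1]$, with profile independent of $k$, that equals $1$ for $|z|\le30$ and $0$ for $|z|\ge31$. For a node $v$ of level $j$ and $\xi\in\br^d$, set
\[
\chi_{v,s}(\xi)=\chi\Big(\frac{\xi_{j,s}-c_{v,s}}{h_j}\Big)\quad(s\le m),\qquad \chi_{v,m+1}=0 .
\]
Define weights by $\theta_\emptyset=1$ and $\theta_{vs}=\theta_v\,(1-\chi_{v,s})\prod_{s'<s}\chi_{v,s'}$. The weights of the nodes of level $j$ are nonnegative, sum to one, and depend only on the blocks of levels less than $j$. Put
\begin{equation}\label{eq:Psi}
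\Psi_j(\xi)=\sum_{v\text{ of level }j}\theta_v(\xi)\sum_{s=1}^m(c_{v,s}\cdot\xi_{j,s})\,\chi\Big(\frac{\xi_{j,s}}{h_{j-1}}\Big),
\qquad\Psi=\sum_{j=1}^n\Psi_j .
\end{equation}
The gradient of $\Psi$ will be the apparent displacement of the target. Although~\eqref{eq:Psi} has exponentially many terms, its derivatives are small.

\begin{lemma}\label{lem:Psi}
For $0\le q\le p+1$, we have $\|D^q\Psi_j\|\lesssim w_jh_{j-1}^{1-q}$.
\end{lemma}
\begin{proof}
Let $\kappa=C_1/h_{j-1}$ and $a=C_1mw_jh_{j-1}$ for a large constant $C_1=C_1(p)$. Each inner sum in~\eqref{eq:Psi} has $q$-th derivative at most $a\kappa^q$. The function $\Psi_j$ is obtained from these sums by a binary tree, of height at most $nm$, of operations
\[
(F_0,F_1)\mapsto F=(1-\omega)F_0+\omega F_1 .
\]
Here $\omega$ is some $\chi_{v,s}$ of level less than $j$, so $0\le\omega\le1$ and $2\|D^i\omega\|\le\kappa^i$ for $1\le i\le p+1$. Suppose that $F_0$ and $F_1$ have $q$-th derivatives at most $a(t\kappa)^q$ for all $q\le p+1$. By the Leibniz rule,
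\[
\|D^qF\|\le a(t\kappa)^q+\sum_{i=1}^q\binom qi\kappa^i\,a(t\kappa)^{q-i}=a\big((t+1)\kappa\big)^q .
\]
Induction on the height gives $\|D^q\Psi_j\|\le a((nm+1)\kappa)^q$.
\end{proof}

The second lemma constructs the manifold. The levels are switched on in separate shells, with coarse levels closer to the target. This prevents the large derivatives of fine levels from multiplying the amplitudes of coarse ones.

\begin{lemma}\label{lem:lens}
There is a metric $G\in\HC_d^p$, equal to $G_0$ outside $U$, whose distance satisfies $|\dist(x,\xs)-\dist_0(x,\xs)|\le0.01$ for all $x$, and which has the following property. For every $x\notin U$ there are a unit vector $\xi$, a point $Y$, and numbers $|E|\lesssim\ell^2$ and $\sigma\in[1/4,20]$ such that
\begin{equation}\label{eq:apparent}
Y=\frac{\xs+\nabla\Psi(\xi)}{1+E},\qquad|Y-\xs|\le0.01,\qquad\xi=Y+\sigma(Y-x),
\end{equation}
and $\Log_x\xs$ is a positive multiple of $Y-x$.
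\end{lemma}
\begin{proof}
\emph{Step 1: the apparent target.} Let $r_j=(1+j/n)/20$. Choose smooth functions $\eta_j(x)\in[0,1]$ that equal $0$ for $|x-\xs|\le r_{j-1}$ and $1$ for $|x-\xs|\ge r_j$, with $\|\eta_j\|_{C^{p+1}}\lesssim1$. Define
\[
P(x,\xi)=\sum_j\eta_j(x)\Psi_j(\xi),\qquad E=\xi\cdot\nabla_\xi P-P,\qquad Y=\frac{\xs+\nabla_\xi P}{1+E}.
\]
For $|\xi|\le1$, Lemma~\ref{lem:Psi} and $w_j\le\ell h_{j-1}$ give
\[
|E|+|Y-\xs|\lesssim w_1\le\ell^2,\qquad\|DY\|\lesssim\ell .
\]
On the set $|x|\le1$, $|y|\le0.6$, $|x-y|\ge0.03$, the derivatives of $\Xi(x,y)$ are bounded independently of $d$, as its explicit formula shows. Hence, when $|x-\xs|\ge0.04$, the map $\xi\mapsto\Xi(x,Y(x,\xi))$ is a $\frac12$-contraction of the closed unit ball. Its fixed point $\xi(x)$ is a unit vector, and it is smooth in $x$ by the implicit function theorem.

For $x\notin U$ we have $P=\Psi$, so~\eqref{eq:apparent} holds with $\sigma=|\xi-Y|/|Y-x|$. The range of $\sigma$ follows from $|\xi-Y|\in[0.49,1.51]$ and $|Y-x|\in[0.09,1.51]$.

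\emph{Step 2: the future distance function.} Put
\[
W(x,\xi)=1-\xs\cdot\xi-P(x,\xi)=(1+E)(1-Y\cdot\xi),
\]
\[
\varrho(x)=\beta(x,\xi(x))-\log W(x,\xi(x))+\tfrac12\log(1-|\xs|^2).
\]
By~\eqref{eq:busemann},
\[
\varrho(x)=\dist_0(x,Y)-\log(1+E)+\tfrac12\log\frac{1-|\xs|^2}{1-|Y|^2}.
\]
For $0.04\le|x-\xs|\le r_0$ we have $P=0$, so $\varrho=\dist_0(\cdot,\xs)$ there. We extend $\varrho$ inward by this formula. Then $|\varrho-\dist_0(\cdot,\xs)|\le0.01$ everywhere, and $\varrho$ is smooth and positive away from $\xs$.

We have $\nabla_\xi\log W=-Y/(1-Y\cdot\xi)$. This is also the gradient of $\beta(Y,\cdot)$ at $\xi$, with $Y$ held fixed. By~\eqref{eq:busemann}, $\xi(x)$ is therefore a critical point of $\beta(x,\cdot)-\log W(x,\cdot)$ on the unit sphere. So the derivative of $\xi(x)$ does not contribute to $d\varrho$:
\begin{equation}\label{eq:drho}
d\varrho=(d_x\beta)(x,\xi(x))+\frac1W\sum_j\Psi_j(\xi(x))\,d\eta_j .
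\end{equation}

\emph{Step 3: the metric.} Let $\|\cdot\|_0$ denote the norm of $G_0$, and set $G=\|d\varrho\|_0^2\,G_0$. The conformal factor equals $1$ for $|x-\xs|\le r_0$, where we extend it to $\xs$. By~\eqref{eq:drho} it also equals $1$ outside $U$. In the shell $r_{j-1}\le|x-\xs|\le r_j$, only $d\eta_j$ can be nonzero, so
\begin{equation}\label{eq:factor}
\|d\varrho\|_0^2-1=\Psi_j(\xi(x))\,Q(x),\qquad
Q=\frac{2\langle d_x\beta,d\eta_j\rangle_0}{W}+\frac{\Psi_j\,\|d\eta_j\|_0^2}{W^2}.
\end{equation}
Write $h=h_{j-1}$. In this shell $P$ involves only $\Psi_1,\dots,\Psi_j$. By Lemma~\ref{lem:Psi}, the $q$-th derivative of $(x,\xi)\mapsto\Xi(x,Y(x,\xi))$ is $\lesssim h^{1-q}$ for $1\le q\le p$. Measure $x$ and $\xi$ in units of $h$. Then all these derivatives are $\lesssim1$, and the contraction constant is still $1/2$. Differentiating the fixed-point equation and returning to the original units gives
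\[
\|D^q\xi(x)\|\lesssim h^{1-q}\qquad(1\le q\le p).
\]
Since $W\ge0.4$ and $|x|\le0.6$, the chain rule now gives, for $0\le q\le p$,
\[
\|D^q(\Psi_j\circ\xi)\|\lesssim w_jh^{1-q},\qquad\|D^qQ\|\lesssim h^{-q}.
\]
Thus~\eqref{eq:factor} has $C^p$ norm $\lesssim w_jh^{1-p}=\ell$, and $G\in\HC_d^p$.

\emph{Step 4: the logarithm.} The $G$-gradient of $\varrho$ has unit length, so $\varrho\le\dist(\cdot,\xs)$. The negative gradient flow has unit speed and decreases $\varrho$ at unit rate. Since $G$ is complete and $\varrho$ vanishes only at $\xs$, the flow from $x$ reaches $\xs$ at time $\varrho(x)$. Hence $\varrho=\dist(\cdot,\xs)$ and $\Log_x\xs=-\varrho\grad\varrho$. For $x\notin U$, Eq.~\eqref{eq:drho} shows that this vector points along $\xi-x=(1+\sigma)(Y-x)$.
\end{proof}

The third lemma shows that the oracle's answers, which ignore $\xs$, are valid for this metric.

\begin{lemma}\label{lem:valid}
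Every covector $e$ chosen in Section~\ref{sec:instance} gives a cut of depth $h_n/50$. Consequently, if $\epsilon\le h_n/100$, the oracle is a separation oracle for $S=B(\xs,\epsilon)$, and $S\subseteq U\cap B(o,1)$.
\end{lemma}
\begin{proof}
Let $x\notin U$, and take $\xi,Y,E,\sigma$ from Lemma~\ref{lem:lens}. We first show that, if a node $v$ of level $j$ has $\theta_v(\xi)=1$, then each of its keys $c=c_{v,s}$ satisfies
\begin{equation}\label{eq:key}
|Y_{j,s}-c|\le\tfrac1{100}\max\{h_j,\ |x_{j,s}-c|\}.
\end{equation}
Block $(j,s)$ of $\xs$ is zero. The functions $\Psi_i$ with $i<j$ do not depend on this block, and those with $i>j$ have gradients $\lesssim\ell h_j$. There are two cases.
\begin{itemize}
\item Suppose $|\xi_{j,s}|\le30h_{j-1}$. Then block $(j,s)$ of $\nabla\Psi_j(\xi)$ is exactly $c$. Hence $|Y_{j,s}-c|\lesssim\ell h_j+\ell^2w_j=2\ell h_j$.
\item Suppose $|\xi_{j,s}|>30h_{j-1}$. Both $|Y_{j,s}|$ and $|c|$ are $\lesssim w_j$, hence at most $h_{j-1}/200$. By~\eqref{eq:apparent}, $|x_{j,s}-Y_{j,s}|=|\xi_{j,s}-Y_{j,s}|/\sigma\ge1.4h_{j-1}$. Hence $|x_{j,s}-c|\ge h_{j-1}$.
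\end{itemize}
In both cases~\eqref{eq:key} follows.

Next we show by induction that $\theta_v(\xi)=1$ for every node visited by Algorithm~\ref{alg:scan}. This holds at the root. At a visited node, we combine~\eqref{eq:key} with
\[
\xi_{j,s}-c=(1+\sigma)(Y_{j,s}-c)-\sigma(x_{j,s}-c).
\]
If $x$ matches $c$, then $|\xi_{j,s}-c|\le20.21h_j$, so $\chi_{v,s}(\xi)=1$. If $x$ is far from $c$, then
\[
|\xi_{j,s}-c|\ge\big(\sigma-\tfrac{1+\sigma}{100}\big)\,200h_j>31h_j,
\]
so $\chi_{v,s}(\xi)=0$. The algorithm moves to $vs$ only if $x$ matches the first $s-1$ keys and, when $s\le m$, is far from the next. In that case $\theta_{vs}(\xi)=1$.

A selected key $c$ belongs to a visited node and is not matched. By~\eqref{eq:key},
\[
e\cdot(x-Y)\ge0.99\,|x_{j,s}-c|\ge0.99h_n .
\]
For the radial covector, $e\cdot(x-Y)\ge0.75-0.51\ge h_n$.

It remains to normalize. By~\eqref{eq:klein}, the vector $Y-x$ at $x$ has norm at most $1.51/(1-|x|^2)$. The dual norm of $e$ is at most $1$, and it equals $1-|x|^2$ for the radial covector. In both cases $\|e\|_0\|Y-x\|_0\le4$. Since $\dist(x,\xs)\ge0.09$ outside $U$, the depth of the cut is
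\[
\dist(x,\xs)\,\frac{e\cdot(x-Y)}{\|e\|_0\,\|Y-x\|_0}\ge\frac{0.09\cdot0.99}{4}\,h_n\ge\frac{h_n}{50}.
\]
The remaining answers at $x\notin S$ have depth $\dist(x,\xs)>\epsilon$. The inclusions follow from $\epsilon<0.09$ and $\dist(o,\xs)\le0.56$.
\end{proof}

The last lemma shows that each call reveals at most one new key.

\begin{lemma}\label{lem:hard}
On the random instance with $\epsilon\le h_n/100$, an algorithm that makes fewer than $N$ calls outputs a point of $U$ with probability at most
\[
N^2(200\ell)^k+N\,5^{2-d_0}.
\]
\end{lemma}
\begin{proof}
Fix the algorithm's random choices, and treat its output as one more separation query. Consider a \emph{simulated run}. Geodesic calls are answered with $G_0$. If call $t$ is a separation query, it is answered as though the point were outside $U$ and far from all keys numbered $t$ or higher.

We claim that simulated answer $t$ depends only on the query and on keys $1,\dots,t$. If leaf $i$ is $v\,s\,(m+1)\cdots(m+1)$, then leaf $i+1$ is $v\,(s+1)\,1\cdots1$. So Algorithm~\ref{alg:scan} reaches leaf $i+1$ only if the query matches key $i$. At simulated call $t$, it therefore either stops at a near key numbered below $t$, or reaches a leaf numbered at most $t\le N$. This proves the claim.

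It follows that simulated call $t$ is independent of $\xs$ and of keys $t,\dots,N$. Its point fails to be far from a given one of these keys with probability at most $(200h_j/w_j)^k=(200\ell)^k$.

Each simulated call concerns a point or a straight segment. Its projection to the $x_0$-coordinates lies in a two-dimensional linear subspace. If the point or segment meets $U$, then $\xs$ is within $1/10$ of that subspace. The squared distance from a uniform unit vector of $\br^{d_0}$ to such a subspace has distribution $\mathrm{Beta}((d_0-2)/2,1)$. Since $|\xs|=1/2$, this event has probability $5^{2-d_0}$.

By a union bound, none of these events occurs, except with the stated probability. In that case the true run equals the simulated run, by induction on $t$. The separation answers agree by construction. A hyperbolic geodesic that avoids $U$ is also a $G$-geodesic, with the same metric around it, and it is the only $G$-geodesic between its endpoints. So the geodesic answers agree as well. In particular, the output is outside $U$.
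\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Take $p=2$, so that $h_n=\ell^{2n+1}$. By Lemmas~\ref{lem:lens}--\ref{lem:hard}, at least $N$ calls are needed whenever $\epsilon\le h_n/100$ and the probability in Lemma~\ref{lem:hard} is below $1/2$.

For (a), let $\ell=d^{-C_0}$ and $m=\lfloor d^{1/4}\rfloor$. Let $n$ be the largest integer with $\ell^{2n+1}\ge100\epsilon$, and let $k=n$. If $2^{-d^{1/3}}\le\epsilon\le d^{-4C_0}$, then $1\le n\le d^{1/3}$, so $nmk\le d/2$. We have $d^{n/5}\le N\le d^{n/3}$ and $200\ell\le1/d$. The probability is therefore at most
\[
d^{-n/3}+d^{n/3}\,5^{2-d/2}=o(1).
\]
By maximality of $n$, $\epsilon^{-1}\le100\,d^{C_0(2n+3)}\le d^{6C_0n}$. Hence $N\ge\epsilon^{-1/(30C_0)}$.

For (b), let $m=k=1$, $n=\lfloor d/2\rfloor$ and $\ell=4^{-d}$. Then $h_n\ge4^{-d(d+1)}\ge100\epsilon$ and $N=2^n-1\ge2^{d/3}$. The probability is at most $200\cdot2^{-d}+2^{d/2}5^{2-d/2}=o(1)$. \qed

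\subsection{Proof of Corollary~\ref{cor:minty}}
Use the instance of Theorem~\ref{thm:main}(a) with $\epsilon=9\mu$. Outside $S$, let $F(x)$ be the oracle's answer. On $S\setminus\{\xs\}$ let $F=\grad\dist(\cdot,\xs)$, and put $F(\xs)=0$. On $B(o,2)$ we have $\dist(x,\xs)\le3$, so
\[
\langle F(x),\Log_x\xs\rangle\le-\min\{\epsilon,\dist(x,\xs)\}\le-\mu\dist(x,\xs)^2 .
\]
The proof of Lemma~\ref{lem:hard} does not use the answers inside $U$, and $B(\xs,1/20)\subseteq U$. \qed

\subsection{Proof of Theorem~\ref{thm:smooth}}
Let $\ell=d^{-C_0}$, $m=\lfloor d^{1/4}\rfloor$ and $k=n=\lfloor\log d/(2\log(p+1))\rfloor$. By~\eqref{eq:scales}, $h_j=\ell^2h_{j-1}^{p-1}\ge h_{j-1}^{p+1}$. Hence $h_n\ge\ell^{\sqrt d}\ge100\cdot2^{-d}$. As in part (a) above, the probability in Lemma~\ref{lem:hard} is $o(1)$, and $N\ge d^{n/5}$. \qed

\section{Missing Proofs for the Upper Bound}\label{app:upper}
\subsection{Technical lemmas}
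We use the following form of the ellipsoid method with accuracy certificates.

\begin{proposition}[Nemirovski, Onn and Rothblum~\cite{NOR}]\label{prop:NOR}
Let $\mathcal Z\subset\br^D$ be a convex body with a separation oracle. Suppose it contains a ball of radius $a$ and lies in a given ball of radius $b$. Let a procedure assign to each queried $Z_i\in\mathcal Z$ a vector $e_i$ with $|e_i|\le2$. For $0<\delta\le a$, using $\poly(D,\log(2b/\delta))$ calls and operations, one can compute queries $Z_i$ and convex weights $\lambda_i$ such that
\[
\sum_i\lambda_i\,e_i\cdot(Z_i-Z)\le\delta\qquad\text{for all }Z\in\mathcal Z .
\]
\end{proposition}

Let $H_x$ be the Hessian of $\frac12\dist(\cdot,\xs)^2$ at $x$.

\begin{lemma}\label{lem:taylor}
Under the assumptions of Theorem~\ref{thm:upper}, there is a constant $A\ge2$ such that the following hold whenever $\dist(x,\xs)\le3$. Every vector returned by the separation oracle at $x$ has depth $\epsilon/A$. We have $I\preceq H_x\preceq AI$. Finally,
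\begin{equation}\label{eq:taylor}
\big\|\Gamma_{x'}^x\Log_{x'}\xs-\Log_x\xs+H_xv\big\|\le A\|v\|^2\qquad\text{for }x'=\Exp_xv,\ \|v\|\le1 .
\end{equation}
\end{lemma}
\begin{proof}
By Rauch comparison, $\Exp_x$ is $A$-Lipschitz on the ball of radius $4$. So $\Log_xS$ contains the ball of radius $\epsilon/A$ about $\Log_x\xs$, which gives the first claim. The second claim is Hessian comparison.

The covariant derivative of $x\mapsto\Log_x\xs$ is $-H_x$, so for~\eqref{eq:taylor} it suffices to bound $\nabla H$. Let $\gamma:[0,1]\to\mathcal M$ be the geodesic from $\xs$ to $x$. In a parallel frame along $\gamma$ we have $H_x=J'(1)J(1)^{-1}$, where
\[
J''+R(J,\gamma')\gamma'=0,\qquad J(0)=0,\quad J'(0)=I .
\]
Move $x$ at unit speed, keeping the frame at $x$ parallel. The variation of $\gamma$ is a Jacobi field, so it and its derivative are bounded. The frame along $\gamma$ then rotates at a bounded rate, because $R$ is bounded. Since $\nabla R$ is bounded, the coefficient matrix of the equation changes at a bounded rate. By Gr\"onwall's inequality, so do $J(1)$ and $J'(1)$. Nonpositive curvature gives $\|J(1)^{-1}\|\le1$, so $\nabla H$ is bounded.
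\end{proof}

\begin{lemma}\label{lem:deepen}
Let $r\le1/(8A)$ and $B(x,r)\subseteq B(\xs,3)$. Given a procedure that returns cuts of depth $4Ar^2$ at points of $B(x,r)$, one can compute a cut of depth $r$ at $x$ with $\poly(d,\log(1/r))$ calls and operations.
\end{lemma}
\begin{proof}
Treat the pair $(\Log_x\xs,H_x)$ as the unknown, and let
\[
\mathcal Z=\{(V,H):\|V\|\le r,\ I\preceq H\preceq AI\}.
\]
Given $Z_i=(V_i,H_i)\in\mathcal Z$, set $v_i=H_i^{-1}V_i$, so that $\|v_i\|\le r$. Obtain a cut at $\Exp_xv_i$ and transport it to a unit vector $g_i$ at $x$. The linear functional $L_i(V,H)=\langle g_i,V-Hv_i\rangle$ has norm at most $2$ and vanishes at $Z_i$. By~\eqref{eq:taylor},
\[
L_i(\Log_x\xs,H_x)\le-3Ar^2 .
\]
Proposition~\ref{prop:NOR} gives convex weights with $\sum_i\lambda_iL_i\ge-Ar^2$ on $\mathcal Z$. Let $\bar g=\sum_i\lambda_ig_i$. Evaluating at $(V,H_x)\in\mathcal Z$ and subtracting cancels the terms with $H_x$:
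\[
\langle\bar g,\Log_x\xs-V\rangle\le-2Ar^2\qquad\text{for all }\|V\|\le r .
\]
Hence $\bar g\ne0$. Taking $V=-r\bar g/\|\bar g\|$ shows that $\bar g/\|\bar g\|$ has depth $r$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:upper}}
The algorithm stops as soon as a query lies in $S$. Let $r_i=2^{-2^i}/(4A)$, so that $r_{i+1}=4Ar_i^2$ and $\sum_ir_i\le1$. For $i=\lceil\log_2\log_2(1/\epsilon)\rceil$, the separation oracle returns cuts of depth $r_i$. Applying Lemma~\ref{lem:deepen} recursively produces a cut $g$ of depth $r_0=1/(8A)$ at any $x\in B(\xs,1)$, within the stated number of operations.

Start at $o$ and repeat the update $x\gets\Exp_x(-r_0g/A)$. Since $H\preceq AI$, each step decreases $\dist(x,\xs)^2$ by at least $r_0^2/A$. This can happen only $O(1)$ times, so some query lies in $S$ before then. \qed

\section{Missing Proofs for the Metric Model}\label{app:metric}
The notation of this appendix is independent of Section~\ref{sec:instance}. Let
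\[
n=\Big\lfloor\frac{\log d}{\log(p+3)}\Big\rfloor,\qquad m=\lfloor d/n\rfloor,\qquad T=m^{n-1},
\]
\[
h_1=e^{-\sqrt d},\qquad w_j=h_j^{p+2},\qquad h_{j+1}=h_j^{p+3},\qquad u=h_{n+1}\ge e^{-d^{3/2}}.
\]
Divide the first $nm$ coordinates into $n$ consecutive blocks of size $m$. Let $\pi_jx$ consist of the blocks before block $j$. The adversary maintains a smooth map $\psi$, initially zero. Its component $\psi_i$ depends only on $\pi_jx$ when $i$ lies in block $j$, and $\psi_i=0$ for $i>nm$. Put
\[
z(x)=x-\psi(x),\qquad G=Dz^\top Dz,\qquad f(x)=\max_{i\le nm}\ (u/3)^{nm-i}\,|z_i(x)| .
\]
The triangular map $z$ is a diffeomorphism, and it is an isometry from $G$ to Euclidean space. So $G$ is complete and flat, and $f$ is $1$-Lipschitz and geodesically convex, with $\min f=0$. We will have $\|\psi\|_{C^{p+1}}=o(1/d)$ at all times. This gives the required bounds on $G$ and on the minimizer.

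Call $x$ \emph{open at $i$} if $|z_l(x)|\le u$ for all $i<l\le nm$. Suppose that $|x|\le1$ and $x$ is not open at $i$. Since $|z(x)|\le2$, the terms $1,\dots,i$ in $f$ are strictly inactive near $x$. Moreover,
\begin{equation}\label{eq:closed}
f(x)>u\,(u/3)^d\ge e^{-d^3}.
\end{equation}

\subsection{Technical lemmas}
Throughout, there are at most $T$ queries.

\begin{lemma}\label{lem:move}
Let $i$ lie in block $j$. Let $\mathcal A$ be a set of queries such that $\pi_j\mathcal A$ is at distance at least $h_j/(2m)$ from $\pi_jx$ for every answered query $x$ that is open at $i$. Then $\psi_i$ can be changed so that $|z_i|\ge w_j$ on $\mathcal A$. This \emph{move} preserves all past answers, and the indices at which answered queries are open. It has $C^{p+1}$ norm at most $(dT)^Ch_1$, where $C=C(p)$.
\end{lemma}
\begin{proof}
We may assume $\mathcal A\ne\emptyset$. We construct a smooth function $\omega$ of $\pi_jx$ that equals $1$ on $\mathcal A$, equals $0$ on the answered queries open at $i$, and is constant near every query. If no answered query is open at $i$, take $\omega=1$.

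Otherwise let $\delta=h_j/(2m)$, and mollify the Euclidean distance to $\pi_j\mathcal A$ with a product kernel supported in the ball of radius $\delta/4$. The result is at most $\delta/4$ on $\mathcal A$ and at least $3\delta/4$ on the open queries. Its values at the queries avoid some open subinterval of $[\delta/4,3\delta/4]$ of length $\delta/(2T+2)$. Compose it with a smooth step from $1$ to $0$ in the middle half of that subinterval. This gives $\omega$, with $\|D^q\omega\|\le(dT)^{O(1)}h_j^{-q}$ for $q\le p+1$.

Choose $b\in[0,3Tw_j]$ at distance at least $w_j$ from each of the at most $T$ values of $z_i$ on $\mathcal A$, and add $b\,\omega$ to $\psi_i$. The norm bound follows from $w_jh_j^{-p-1}\le h_1$. Near every past query, $Dz$ and hence $G$ are unchanged. The value of $z_i$ changes only at past queries that are not open at $i$. There it affects neither $f$ nearby nor openness at any index.
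\end{proof}

\begin{lemma}\label{lem:delay}
Let $1\le j\le n$, and let $\mathcal Q$ be the set of queries answered so far. Let $\Delta(x)$ be the Euclidean distance from $\pi_jx$ to $\pi_j\mathcal Q$, with $\Delta=\infty$ if $\mathcal Q=\emptyset$. Using moves in blocks $j,\dots,n$, the adversary can answer the next $m^{n-j}$ queries so that each of them that is open at $(j-1)m$ has $\Delta\le h_j$.
\end{lemma}
\begin{proof}
We use downward induction on $j$. For $j=n$ there is one query $x$. If $\Delta(x)>h_n$, apply Lemma~\ref{lem:move} with $i=nm$ and $\mathcal A=\{x\}$ before answering. Then $|z_{nm}(x)|\ge w_n>u$, so $x$ is not open at $(n-1)m$.

For $j<n$ there are $m$ stages. In stage $s$, let $i=jm-s+1$. The invariant at the start of the stage is that every answered query open at $i$ has $\Delta\le(s-1)h_j/m$. For $s=1$ this holds because $\Delta=0$ on $\mathcal Q$.

Let $\mathcal A$ be the set of answered queries with $\Delta>(s-\frac12)h_j/m$. By the invariant, Lemma~\ref{lem:move} applies and makes $|z_i|\ge w_j$ on $\mathcal A$. Then answer $m^{n-j-1}$ queries with the strategy for $j+1$, which does not change $z_i$.

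Suppose that one of these new queries $x$ is open at $i-1$. Then it is open at $jm$, so some query $x'$ from before the stage has $|\pi_{j+1}(x-x')|\le h_{j+1}$. Since $z_i$ is a $2$-Lipschitz function of $\pi_{j+1}x$,
\[
|z_i(x')|\le u+2h_{j+1}<w_j .
\]
Thus $x'\notin\mathcal A$, and
\[
\Delta(x)\le(s-\tfrac12)h_j/m+h_{j+1}\le sh_j/m .
\]
Earlier queries that are open at $i-1$ are also open at $i$, so they satisfy the same bound. This is the invariant for the next stage. After stage $m$ it is the claim.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:metric}}
Apply Lemma~\ref{lem:delay} with $j=1$ and $\mathcal Q=\emptyset$. The strategy makes at most $m+\dots+m^{n-1}+T\le3T$ moves. Since $T\le e^{(\log d)^2}$, at all times
\[
\|\psi\|_{C^{p+1}}\le3T(dT)^Ce^{-\sqrt d}=o(1/d).
\]
All answers are consistent with the final $G$ and $f$. Since $\Delta=\infty$, none of the first $T$ queries is open at $0$. Count the output as a query. By~\eqref{eq:closed}, an algorithm with fewer than $T$ calls has $f(\hat x)>e^{-d^3}$. Finally, $T=\lfloor d/n\rfloor^{n-1}>d^{c\log d}$ for a suitable $c=c(p)>0$. \qed

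\end{document}
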